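\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{tikz}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[K-stability and canonical metrics]{K-stability and canonical metrics on toric surfaces and group compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32Q26; Secondary: 14M25, 14M27, 53C55.}
\keywords{K-stability, extremal metric, toric surface, wonderful compactification.}

\begin{abstract}
In this paper, we prove two non-existence theorems for canonical metrics on spherical varieties. First, the Yau-Tian-Donaldson conjecture for extremal metrics fails on toric surfaces: every smooth projective toric surface has a toric blow-up with a relatively K-stable polarization that contains no extremal metric. Second, every toroidal $\mathbb Q$-Fano compactification of a simple group of large rank is K-unstable. In particular, only finitely many wonderful compactifications of simple groups are K\"ahler-Einstein.
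\end{abstract}

\maketitle

\section{Introduction}

The Yau-Tian-Donaldson conjecture predicts that a polarized manifold carries a constant scalar curvature K\"ahler (cscK) metric exactly when it is K-stable \cite{Do1}. Sz\'ekelyhidi \cite{Sz} formulated its version for extremal metrics in terms of relative K-stability. Correspondences with stronger stability notions are now available \cite{BoJ,DZ,Tr}. On the other hand, Liu \cite{Liu} recently found a K-polystable polarized fivefold with no extremal metric. It remains to understand on which classes of manifolds the original conjectures hold, and which manifolds are stable.

Spherical varieties are a natural class for both questions, because their stability is a property of convex functions on a polytope \cite{Do1,De3}. The cscK conjecture holds in rank one \cite{De4} and for toric surfaces \cite{Do1,Do2}. The starting point of the latter theorem is a reduction to \emph{simple} piecewise linear functions $\max\{0,\ell\}$. Wang-Zhou \cite{WZ} took up this reduction for extremal metrics on toric surfaces, and Li-Zhou \cite{LZ} for spherical varieties of rank two. The existence theory for extremal metrics on toric surfaces is due to Chen-Li-Sheng \cite{CLS2}.

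In these reductions $\ell$ has real coefficients, while a test configuration requires rational ones. Donaldson \cite{Do1} showed that the difference does not matter in the cscK case. Our main result shows that it does matter for extremal metrics.

\begin{theo}\label{thm1}
Let $M_0$ be a smooth projective toric surface. There are a surface $M$, obtained from $M_0$ by finitely many blow-ups at torus fixed points, and an ample line bundle $L$ on $M$ such that:
\begin{enumerate}
\item $(M,L)$ is K-stable relative to a maximal torus of its automorphism group;
\item $c_1(L)$ contains no extremal K\"ahler metric.
\end{enumerate}
Moreover, the extremal affine function of $(M,L)$ is positive on the moment polygon.
\end{theo}

\begin{rem}
The conjecture of \cite{Sz} thus fails in the lowest possible dimension, and in rank two. In our examples the relative Futaki functional vanishes only on convex functions whose creases lie on the two lines $y=\pm\sqrt2$. This is consistent with \cite{Do2}, since the Futaki character is non-zero, and with existence theorems that assume uniform stability or allow real creases. The Picard number of $M$ is large, and we have not tried to minimize it.
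\end{rem}

We next turn to Fano compactifications of a simple group $\mathcal G$, the other main class of examples in \cite{LZ}. Their K-stability is decided by a barycenter \cite{De1,De2}, which has been computed mostly in small rank. The basic example is the wonderful compactification of an adjoint group \cite{DP}; for $PGL_n(\mathbb C)$ it is the variety of complete collineations. It is a smooth Fano variety, and it is K\"ahler-Einstein in the cases computed in \cite{De1}. We know of no earlier case in which it is not. A compactification is called \emph{toroidal} if it dominates the wonderful compactification of the adjoint group. Denote by $\delta(M)$ the stability threshold \cite{FO,BJ}, so that $M$ is K-semistable if and only if $\delta(M)\geq1$. Then we have:

\begin{theo}\label{thm2}
There is an integer $r_0$ with the following property. If $\mathcal G$ is a connected complex simple group of rank $r\geq r_0$, then every toroidal $\mathbb Q$-Fano $\mathcal G$-compactification $M$ satisfies $\delta(M)<r^{-1/5}$. In particular, $M$ is K-unstable.
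\end{theo}

\begin{cor}\label{cor}
\begin{enumerate}
\item The wonderful compactification of a simple adjoint group of rank at least $r_0$ has no K\"ahler-Einstein metric. Every solution of the normalized K\"ahler-Ricci flow on it is of Type II.
\item Among the toroidal $\mathbb Q$-Fano compactifications of all simple groups, of all dimensions, only finitely many admit a (singular) K\"ahler-Einstein metric.
\end{enumerate}
\end{cor}

We do not compute $r_0$, and the exponent $1/5$ is not claimed to be optimal.

The idea that an irrational double root can hide an obstruction from test configurations is due to Apostolov-Calderbank-Gauduchon-T\o nnesen-Friedman \cite{ACGT}; see also \cite{Liu}. Their examples are fibred over curves of higher genus. On a toric surface we obtain the required quartic from the extremal affine function instead. We then approximate a model by Delzant polygons, in the spirit of the unstable examples in \cite{Do1}. The approximation has to keep certain moments \emph{exactly}, which leads to a problem of Waring type. The proof of Theorem \ref{thm2} was suggested by the entropic repulsion of a random interface from a wall \cite{BEF}. Neither proof uses the reductions of \cite{WZ,LZ}.

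The paper is organized as follows. Section \ref{pre} collects the known results that we use. In Section \ref{model} we solve a variational problem on a trapezoid and study its perturbations. Theorem \ref{thm1} is proved in Section \ref{constr}, and Theorem \ref{thm2} and Corollary \ref{cor} in Section \ref{fano}. The Appendix contains the arithmetic lemma needed in Section \ref{constr}.

\section{Stability of toric surfaces and group compactifications}\label{pre}

\subsection{Polarized toric surfaces}
Let $\mathfrak M\subset\mathbb R^2$ be a lattice and $P$ a convex polygon with vertices in $\mathfrak M_{\mathbb Q}$. It is \emph{Delzant} if the primitive vectors along any two consecutive edges form a basis of $\mathfrak M$. A multiple of $P$ then defines a smooth polarized toric surface $(M,L)$. On an edge with primitive vector $e$, the \emph{lattice length} is $d\sigma=dl/|e|$, where $dl$ is the Euclidean length. Put
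\begin{equation}\label{L}
\mathcal L(u)=\int_{\partial P}u\,d\sigma-\int_Pu\,\Theta\,dx\,dy,
\end{equation}
where the \emph{extremal affine function} $\Theta$ is determined by the condition that $\mathcal L$ vanishes on affine functions. Multiplying $d\sigma$ by a positive constant multiplies $\Theta$ and $\mathcal L$ by the same constant.

The two-dimensional torus is a maximal torus of ${\rm Aut}(M)$. We say that $(M,L)$ is \emph{relatively K-stable} if the relative Futaki invariant of every normal test configuration that is equivariant for this torus is non-negative, and vanishes only for product configurations.

\begin{prop}\label{toric}
\begin{enumerate}
\item {\rm(\cite{Do1,Sz,De3})} $(M,L)$ is relatively K-stable if and only if $\mathcal L(u)>0$ for every non-affine rational piecewise linear convex function $u$ on $P$.
\item {\rm(\cite{CLS1})} If $c_1(L)$ contains an extremal metric, then $\mathcal L(u)>0$ for every non-affine continuous convex function $u$ on $P$.
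\end{enumerate}
\end{prop}

In (2) the metric may be assumed to be torus invariant, by Calabi's theorem \cite{Ca}.

\subsection{Fano group compactifications}\label{grp}
Let $\mathcal G$ be a simple group of rank $r$, with positive roots $\Phi_+$, simple roots $\alpha_1,\dots,\alpha_r$ and closed dominant chamber $\mathfrak a_+$. Put $2\rho=\sum_{\alpha\in\Phi_+}\alpha$. Define the fundamental coweights by $\varpi_j(\alpha_i)=\delta_{ij}$.

Let $M$ be a $\mathbb Q$-Fano $\mathcal G\times\mathcal G$-equivariant compactification of $\mathcal G$. Its prime boundary divisors $D_\nu$ correspond to primitive dominant cocharacters $u_\nu$. The moment polytope of $-K_M$ is
\begin{equation}\label{poly}
P_+=\{y\in\mathfrak a_+\mid u_\nu(y)\leq\lambda_\nu\text{ for all }\nu\},\qquad\lambda_\nu=1+u_\nu(2\rho);
\end{equation}
see \cite{De2} and \cite[Section 5]{LZ}. If $M$ is toroidal, its fan subdivides the dominant chamber \cite{Ti}. In that case a positive integral multiple of each $\varpi_j$ occurs among the $u_\nu$.

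We write $\E$ and $\Prob$ for expectation and probability with respect to the probability measure on $P_+$ proportional to $\pi\,dy$, where
$$\pi(y)=\prod_{\alpha\in\Phi_+}\langle\alpha,y\rangle^2.$$
The space $H^0(M,-kK_M)$ is the sum of the modules $V_\lambda\otimes V_\lambda^*$ over the weights $\lambda\in kP_+$. The summand of weight $\lambda$ vanishes to order $k\lambda_\nu-u_\nu(\lambda)$ along $D_\nu$. By Weyl's dimension formula, the expected vanishing order along $D_\nu$ is $\E[\lambda_\nu-u_\nu(y)]$. Since $D_\nu$ has log discrepancy $1$, the valuative formula for $\delta$ in \cite{BJ} gives
\begin{equation}\label{delta}
\delta(M)^{-1}\geq\E[1-u_\nu(y-2\rho)]\quad\text{for every }\nu.
\end{equation}

\section{A variational problem on a trapezoid}\label{model}

\subsection{The model}
Put $\omega(y)=4+y$ and
$$T=\{(x,y)\mid |y|\leq3,\ |x|\leq\omega(y)\},\qquad\Theta=12(4-y).$$
Let $\sigma$ be the measure on $\partial T$ which equals $2\,dx$ on the top edge, $14\,dx$ on the bottom edge, and $b(y)\,dy$ on each slanted edge, where
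$$b(y)=184\ \text{ for }|y|\leq2,\qquad b(y)=86\ \text{ for }2<|y|\leq3.$$
Let $\mathcal L_T$ be the functional \eqref{L} formed with these data.

\begin{figure}[h]
\begin{tikzpicture}[scale=0.55]
\draw[semithick] (-1,-3)--(1,-3)--(7,3)--(-7,3)--cycle;
\draw[very thick] (2,-2)--(6,2) (-2,-2)--(-6,2);
\draw[dashed] (-5.414,1.414)--(5.414,1.414) (-2.586,-1.414)--(2.586,-1.414);
\draw (0,1.9) node{$y=\sqrt2$} (0,-0.9) node{$y=-\sqrt2$};
\draw (5.2,0) node{$184$} (7.3,2.3) node{$86$} (2.4,-2.6) node{$86$};
\draw (0,3.5) node{$2$} (0,-3.5) node{$14$};
\end{tikzpicture}
\caption{\emph{The trapezoid $T$, its boundary densities and the two creases.}}
\end{figure}

Define
$$F(y)=(y^2-2)^2-49\,(|y|-2)_+^2\quad\text{for }|y|\leq3,$$
and extend $F$ by zero. For $|y|=2+t$ with $0\leq t\leq1$ we have $F=(1-t)(2-t)(t^2+11t+2)$. Hence $F\geq0$, and its zeros in $(-3,3)$ are exactly $\pm\sqrt2$. Also $F'(\pm3)=\mp14$ and $\Theta\omega=12(16-y^2)$. As distributions,
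\begin{equation}\label{F}
F''=(b-\Theta\omega)\,1_{[-3,3]}\,dy+14\,(\delta_3+\delta_{-3}).
\end{equation}

For a function $u$ and $|\xi|\leq1$, put
$$u_\xi(y)=u(\xi\omega(y),y),\qquad J_u(y)=u_1(y)+u_{-1}(y)-\int_{-1}^1u_\xi(y)\,d\xi.$$
Let $I\subset[-3,3]$ be a closed interval. Let $\Psi\geq0$ be a continuous, piecewise smooth function supported in $I$, and let $\beta\geq0$ be a bounded function supported in $I$. Set
$$\Lambda[\Psi,\beta](u)=\int_{-1}^1\langle\Psi'',u_\xi\rangle\,d\xi+\int\beta J_u\,dy.$$
Since $dx=\omega\,d\xi$ on horizontal lines, the top and bottom edges of $T$ both carry the measure $14\,d\xi$. Thus \eqref{F} gives
\begin{equation}\label{LT}
\mathcal L_T=\Lambda[F,b].
\end{equation}

\begin{lem}\label{pos}
Let $u$ be a lower semicontinuous convex function on $T\cap\{y\in I\}$ that is integrable along the boundary of this set. Then $\Lambda[\Psi,\beta](u)\geq0$. If $\beta>0$ inside $I$, equality holds if and only if $u=g(y)+\kappa x$ in the interior, where $\kappa$ is a constant and $g$ is affine on each interval on which $\Psi>0$.
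\end{lem}

\begin{proof}
The function $u$ is finite except possibly at the four vertices, and it is continuous on every segment on which it is finite. Each $u_\xi$ is the restriction of $u$ to a segment, so it is convex. Hence $\langle\Psi'',u_\xi\rangle=\int\Psi\,d(u_\xi')\geq0$. Convexity on horizontal segments gives $J_u\geq0$.

If equality holds, then $J_u=0$ almost everywhere, so $u_{xx}=0$ in the interior. The distributional Hessian of $u$ is positive semidefinite, so $u_{xy}=0$ as well. Thus $u=g(y)+\kappa x$. For such a function $\Lambda[\Psi,\beta](u)=2\int\Psi\,d(g')$, and the lemma follows.
\end{proof}

\subsection{Perturbations of the model}
The next lemma is a form of the compactness argument of \cite[Section 5]{Do1}.

\begin{lem}\label{open}
Let $Q_k\to Q$ be convex polygons converging in the Hausdorff distance, where $Q$ has non-empty interior. Let $\sigma_k$ be measures on $\partial Q_k$ that converge weakly to a measure $\sigma_\infty$ on $\partial Q$, and assume that $\sigma_k\geq c\,dl$ for a fixed $c>0$. For a locally bounded measurable function $w$, put
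$$\mathcal F_k(u)=\int u\,d\sigma_k+\int_{Q_k}uw,\qquad\mathcal F(u)=\int u\,d\sigma_\infty+\int_Quw.$$
Suppose that each $\mathcal F_k$ vanishes on affine functions, and that $\mathcal F(u)>0$ for every non-affine lower semicontinuous convex $u\in L^1(\sigma_\infty)$. Then for large $k$ we have $\mathcal F_k(u)>0$ for every non-affine continuous convex function $u$ on $Q_k$.
\end{lem}

\begin{proof}
Suppose that $\mathcal F_k(u_k)\leq0$ for non-affine $u_k$ along a subsequence. Take the origin $O$ in the interior of $Q$. After subtracting a support function and rescaling, we may assume that
$$u_k\geq u_k(O)=0,\qquad\int u_k\,d\sigma_k=1.$$
We have $u_k(tz)\leq u_k(z)$ for $z\in\partial Q_k$ and $0\leq t\leq1$. Together with $\sigma_k\geq c\,dl$, this gives
$$\int_{Q_k\setminus(1-\epsilon)Q_k}u_k\leq C\epsilon\qquad\text{for }0<\epsilon\leq1.$$
Hence a subsequence converges locally uniformly in the interior of $Q$ to a convex function $u\geq u(O)=0$, and $\int_{Q_k}u_kw\to\int_Quw$. Extend $u$ to $\partial Q$ by radial limits. For $t<1$,
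$$\int u(tz)\,d\sigma_\infty(z)=\lim_k\int u_k(tz)\,d\sigma_k(z)\leq1.$$
By monotone convergence, $\int u\,d\sigma_\infty\leq1$. Therefore
$$0\geq1+\int_Quw\geq\mathcal F(u).$$
The first inequality shows that $u\not\equiv0$, so $u$ is not affine. The second then contradicts the assumption on $\mathcal F$.
\end{proof}

We call the parts $\{y>7/4\}$ and $\{y<-7/4\}$ of a polygon its \emph{caps}.

\begin{prop}\label{perturb}
Let $P_k$ be convex polygons with measures $\sigma_k$ on $\partial P_k$, all symmetric under $x\mapsto-x$. Let $\mathcal L_k$ be the functional \eqref{L} formed with $P_k$, $\sigma_k$ and $\Theta=12(4-y)$. Assume that:
\begin{itemize}
\item[(P1)] $P_k\to T$, $\sigma_k\to\sigma$ weakly, and $\sigma_k\geq c\,dl$ for a fixed $c>0$;
\item[(P2)] $(P_k,\sigma_k)$ coincides with $(T,\sigma)$ on the strip $|y|\leq7/4$;
\item[(P3)] each cap contributes the same amount to $\mathcal L_k(\phi)$ as to $\mathcal L_T(\phi)$, for $\phi=1$ and $\phi=y$.
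\end{itemize}
Then for large $k$ we have $\mathcal L_k(u)\geq0$ for every continuous convex function $u$ on $P_k$. Equality holds if and only if
\begin{equation}\label{null}
u=\text{\rm(affine)}+c_1(y-\sqrt2)_++c_2(y+\sqrt2)_+,\qquad c_1,c_2\geq0.
\end{equation}
\end{prop}

\begin{proof}
Choose a smooth function $\chi$ on $[3/2,3]$ such that
$$\chi(3/2)=0,\quad\chi'(3/2)>0,\quad0<\chi<1\text{ on }(3/2,7/4),\quad\chi=1\text{ on }[7/4,3].$$
Put $F_+=\chi F$ on $[3/2,3]$. Put $b_+=b/2$ on $[3/2,7/4]$ and $b_+=b$ on $(7/4,3]$. Extend both by zero, and let $F_-(y)=F_+(-y)$, $b_-(y)=b_+(-y)$. By \eqref{LT},
$$\mathcal L_T=\Lambda_0+\Lambda_++\Lambda_-,\qquad\Lambda_\pm=\Lambda[F_\pm,b_\pm],\quad\Lambda_0=\Lambda[F-F_+-F_-,\,b-b_+-b_-].$$

The functional $\Lambda_0$ involves only the strip $|y|\leq7/4$. By Lemma \ref{pos} it is non-negative on convex functions. It vanishes exactly on those which have the form \eqref{null} on the strip.

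The functional $\Lambda_+$ has the form of $\mathcal F$ in Lemma \ref{open}, with $Q=T\cap\{y\geq3/2\}$. Its interior density $(F_+''-b_+)/\omega$ is bounded, and equals $-\Theta$ for $y>7/4$. Its boundary density is bounded below by a positive constant; on the bottom edge of $Q$ this holds because $F_+'(3/2)=\chi'(3/2)/16>0$. Since $F_+>0$ on $(3/2,3)$, Lemma \ref{pos} shows that $\Lambda_+$ is positive on non-affine convex functions.

Define $\Lambda_{k,+}$ on $P_k\cap\{y\geq3/2\}$ by keeping the data of $\Lambda_+$ for $y\leq7/4$, and using $\sigma_k$ and $-\Theta$ on the cap. It vanishes on $1$ and $y$ by (P3), and on $x$ by symmetry. By (P1) and Lemma \ref{open}, it is positive on non-affine continuous convex functions when $k$ is large. The same holds for the analogous functional $\Lambda_{k,-}$. By (P2),
$$\mathcal L_k=\Lambda_0+\Lambda_{k,+}+\Lambda_{k,-}.$$
Thus $\mathcal L_k(u)\geq0$. Equality holds if and only if $u$ has the form \eqref{null} on the strip and is affine on each of the sets $\{\pm y\geq3/2\}$. These sets overlap the strip, so this is equivalent to \eqref{null}.
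\end{proof}

\section{Relatively K-stable toric surfaces without extremal metrics}\label{constr}

For a large integer $k$, let $\mathfrak M_k\subset\mathbb Q^2$ be the lattice with basis
$$e_1=\Big(\frac1{k+1},0\Big),\qquad e_2=\Big(0,\frac1k\Big).$$
The vectors $(\pm1,1)=\pm(k+1)e_1+ke_2$ are primitive in $\mathfrak M_k$. We use the basis $e_1,e_2$ to identify the character lattice of $M_0$ with $\mathfrak M_k$. Let $\mathcal E$ be the set of primitive edge vectors of a moment polygon of $M_0$, enlarged so that it is invariant under both coordinate reflections. The coordinates of its elements in the basis $e_1,e_2$ do not depend on $k$. Fix an integer $N\geq3$ larger than their absolute values.

\begin{prop}\label{exist}
For large $k$ there are Delzant polygons $P_k$ for $\mathfrak M_k$, with rational vertices and symmetric under $x\mapsto-x$, with the following properties. Every element of $\mathcal E$ is an edge vector of $P_k$. If $\sigma_k$ is $184$ times the lattice length, then {\rm(P1)--(P3)} hold.
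\end{prop}

\begin{proof}
We treat the two caps together. Put $t=\varepsilon y$, where $\varepsilon=1$ for the upper cap and $\varepsilon=-1$ for the lower one, and work in the coordinates $(x,t)$. The right side of $T$ is $x=4+\varepsilon t$, and $\Theta=12(4-\varepsilon t)$. The edge $t=3$ carries the measure $\gamma\,dx$, where $\gamma=2$ if $\varepsilon=1$ and $\gamma=14$ if $\varepsilon=-1$. By symmetry it suffices to construct the right half of each cap.

On an edge with primitive vector $(p,q)\in\mathbb R^2$ we have $\sigma_k=184|dt|/|q|$ if $q\neq0$, and $\sigma_k=184|dx|/|p|$ if $p\neq0$.

\vskip 6pt
\emph{Step-1. The edge vectors.} Put $d_0=(\varepsilon,1)$. Choose primitive vectors $d_1\in\mathfrak M_k$ of slope $dx/dt<\varepsilon$ such that $d_1\to\frac{184}{86}(\varepsilon,1)$ as $k\to\infty$. For instance, take $d_1=ie_1+je_2$, where $j$ is a prime with $j/k\to184/86$, and $i$ is the largest integer not divisible by $j$ that gives slope less than $\varepsilon$. Put
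$$a_i=-(N+i)e_1+e_2\quad(0\leq i\leq192),\qquad d_2=-m_ke_1+e_2,\qquad d_3=-e_1,$$
where $m_k=\lfloor184k/\gamma\rfloor$. Then $d_2\to(-184/\gamma,0)$. For large $k$, the vectors
$$d_0,\ d_1,\ a_0,\ \dots,\ a_{192},\ d_2,\ d_3$$
are in counterclockwise order.

Add to this list the elements of $\mathcal E$ that lie between $d_0$ and $d_3$. By the choice of $N$, they all come before $a_0$. Whenever two consecutive vectors $v,v'$ do not form a basis, insert the Hirzebruch-Jung chain between them, namely the lattice points on the compact boundary of the convex hull of the non-zero lattice points of ${\rm cone}(v,v')$. The new vectors lie in the triangle with vertices $0,v,v'$.

Any two consecutive vectors of the final list form a basis of $\mathfrak M_k$, and the lengths of all the vectors are bounded independently of $k$. Nothing has been inserted between $a_i$ and $a_{i+1}$, or between $d_2$ and $d_3$.

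\vskip 6pt
\emph{Step-2. A family of caps.} Give every vector of the list other than $d_0,d_1,d_2$ a positive rational lattice length, with total less than $1/k$. We call the corresponding edges \emph{short}.

The lengths of $a_0,\dots,a_{192}$ are chosen as follows. Fix a rational point of the open set $U$ in Lemma \ref{waring}, and write it as $(\sum z_i^2,\sum z_i^4)$ with $96$ distinct rationals $z_i\in(0,1)$. We require these $193$ edges to occupy an interval of heights $[t_*-\kappa,t_*+\kappa]$, with their $192$ inner vertices at the heights $t_*\pm\kappa z_i$. Here $\kappa>0$ is a small rational number depending on $k$.

For $(t_1,t_2)$ near $(2,3)$, draw the following path:
\begin{itemize}
\item follow the line $x=4+\varepsilon t$ up to the height $t_1$;
\item traverse the short edges before $d_1$, and follow $d_1$ up to the height $t_2$;
\item traverse the short edges between $d_1$ and $d_2$;
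\item follow $d_2$ until the last short edge, in the direction $d_3$, ends on $x=0$.
\end{itemize}
The height $t_*$ differs from $t_2$ by a fixed rational number. The path and its mirror image bound a convex cap whose vertices satisfy the Delzant condition. The vertices are rational if $t_1$ and $t_2$ are.

As $k\to\infty$, the cap converges to $\{7/4\leq t\leq t_2,\ |x|\leq4+\varepsilon t\}$. The measure $\sigma_k$ converges to $184\,dt$ on the sides below $t_1$, to $86\,dt$ on the sides above $t_1$, and to $\gamma\,dx$ on the edge $t=t_2$. The convergence is uniform in $(t_1,t_2)$.

\vskip 6pt
\emph{Step-3. A real solution of {\rm(P3)}.} For an affine function $\phi(t)$, let $G_k(t_1,t_2)(\phi)$ be the contribution of the right half of the cap to $\mathcal L_k(\phi)$, minus the corresponding contribution for $T$. Then $G_k$ is a continuous map to a two-dimensional vector space. It converges uniformly to the map $G$ given by
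$$G(\phi)=184\int_{7/4}^{t_1}\phi\,dt+86\int_{t_1}^{t_2}\phi\,dt-12\int_{7/4}^{t_2}(16-t^2)\phi\,dt+\gamma(4+\varepsilon t_2)\phi(t_2)-C(\phi),$$
where $C(\phi)$ is the constant for which $G(2,3)=0$. At $(2,3)$,
$$\partial_{t_1}G(\phi)=98\,\phi(2),\qquad\partial_{t_2}G(\phi)=(2+\gamma\varepsilon)\phi(3)+14\,\phi'.$$
In the basis $\phi=1,\ t-2$, the Jacobian determinant is $98(16+\gamma\varepsilon)$. This is non-zero, since $\gamma\varepsilon$ is $2$ or $-14$. By Brouwer's degree, $G_k$ has a zero for large $k$, and these zeros can be chosen to converge to $(2,3)$.

\vskip 6pt
\emph{Step-4. A rational solution of {\rm(P3)}.} Fix $k$, and take a rational point $(t_1,t_2)$ very close to the zero found in \emph{Step-3}. The error $G_k(t_1,t_2)$ is rational and as small as we wish. We remove it by replacing the $z_i$ with other distinct rationals $z_i'\in(0,1)$.

On the interval $[t_*-\kappa,t_*+\kappa]$ the path is the graph
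$$x=\text{(affine function of $t$)}-\frac k{k+1}\sum_h(t-h)_+,$$
where $h$ runs over the heights $t_*\pm\kappa z_i$. The sum of these heights is always $192t_*$. So the replacement does not move the end points of the graph, and the rest of the path is unchanged. The edge vectors are unchanged too. On all of these edges $\sigma_k=184k\,dt$, so the boundary integral of $\phi(t)$ does not change.

Write $\Delta$ for the change of a quantity under the replacement. If $\psi''=\Theta\phi$, two integrations by parts show that the contribution $-\int x\,\Theta\phi\,dt$ of the interior changes by
$$\frac k{k+1}\,\Delta\sum_h\psi(h).$$
Terms of $\psi$ that are odd in $t-t_*$ cancel in this sum. Since $\Theta=\Theta(t_*)-12\varepsilon(t-t_*)$, the changes for $\phi=1$ and $\phi=t-t_*$ are, respectively,
$$\frac k{k+1}\,\Theta(t_*)\,\kappa^2\,\Delta\sum z_i^2\qquad\text{and}\qquad-\frac{2k}{k+1}\,\varepsilon\,\kappa^4\,\Delta\sum z_i^4.$$
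Both coefficients are rational, and for fixed $k$ they stay away from zero. Hence (P3) holds as soon as $(\sum z_i'^2,\sum z_i'^4)$ equals a certain rational point. This point lies in $U$ if the error is small enough. Lemma \ref{waring} then provides the $z_i'$.

\vskip 6pt
Let $P_k$ be the union of the two caps so obtained and $T\cap\{|y|\leq7/4\}$. It is a Delzant polygon with rational vertices, and every element of $\mathcal E$ occurs as an edge vector. Property (P2) holds because $(\pm1,1)$ are primitive. The convergence in (P1) follows from \emph{Step-2} and \emph{Step-3}. The lower bound in (P1) holds because the primitive edge vectors have bounded length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $P_k$ from Proposition \ref{exist}, with $k$ so large that Proposition \ref{perturb} applies. Let $(M,L)$ be the polarized toric surface defined by a multiple of $P_k$. The fan of $M$ refines that of $M_0$, and both fans are smooth. So $M$ is obtained from $M_0$ by blow-ups at fixed points.

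The functional $\mathcal L_k$ vanishes on affine functions. Hence, up to a positive constant, it is the functional \eqref{L} of $P_k$, and $12(4-y)$ is the extremal affine function. This function is positive on $P_k$ for large $k$.

The creases of a rational piecewise linear function lie on rational lines. Such a function therefore has the form \eqref{null} only if it is affine. By Proposition \ref{toric} (1), $(M,L)$ is relatively K-stable. On the other hand, $\mathcal L_k((y-\sqrt2)_+)=0$. By Proposition \ref{toric} (2), $c_1(L)$ contains no extremal metric.
\end{proof}

\section{K-instability of Fano group compactifications of large rank}\label{fano}

We use the notation of Section \ref{grp}. For any $\mathbb Q$-Fano $\mathcal G$-compactification, put
$$h_j=\max_{y\in P_+}\varpi_j(y-2\rho),\qquad t_j(y)=h_j-\varpi_j(y-2\rho).$$
Then $t_j\geq0$ on $P_+$. Also $h_j\geq0$, since $2\rho\in P_+$.

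\begin{prop}\label{repel}
If $r$ is larger than an absolute constant, then $\max\{h_j,\E t_j\}>r^{1/5}$ for some $j$.
\end{prop}

We need two lemmas. The first says that a root is rarely much smaller than its mean.

\begin{lem}\label{neg}
For every $\alpha\in\Phi_+$ we have $\E\langle\alpha,y\rangle^{-2}\leq\frac92\,(\E\langle\alpha,y\rangle)^{-2}$.
\end{lem}

\begin{proof}
The function $\pi(y)\langle\alpha,y\rangle^{-2}1_{P_+}$ is log-concave. By Pr\'ekopa's theorem, $\langle\alpha,y\rangle$ has a density $s^2g(s)$ on $(0,\infty)$ with $g$ log-concave. The function $p\mapsto m_p=\Gamma(p+1)^{-1}\int s^pg\,ds$ is log-concave for $p\geq0$ \cite{Bo}. In particular $m_0m_3^2\leq m_2^3$. Since $2m_2=1$, we get
$$\E\langle\alpha,y\rangle^{-2}\,(\E\langle\alpha,y\rangle)^2=m_0(6m_3)^2\leq\tfrac92.\qedhere$$
\end{proof}

The second bounds the first-order cost of a translation.

\begin{lem}\label{press}
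The numbers $p_j=\E[\partial_{\alpha_j}\log\pi]$ are non-negative, and
$$\sum_j\varpi_j(2\rho)\,p_j\leq\dim\mathcal G.$$
\end{lem}

\begin{proof}
Let $F_\nu=P_+\cap\{u_\nu=\lambda_\nu\}$, and let $\mu_\nu$ be the Euclidean surface integral of $\pi$ over $F_\nu$, divided by $|u_\nu|\int_{P_+}\pi$. The function $\pi$ vanishes on the walls of $\mathfrak a_+$ and is homogeneous of degree $\dim\mathcal G-r$. The divergence theorem, applied to $\pi\alpha_j$ and to $\pi y$, gives
$$p_j=\sum_\nu u_\nu(\alpha_j)\mu_\nu\geq0,\qquad\dim\mathcal G=\sum_\nu\lambda_\nu\mu_\nu.$$
It remains to note that $\lambda_\nu>u_\nu(2\rho)=\sum_j\varpi_j(2\rho)u_\nu(\alpha_j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{repel}]
Put $a=r^{1/5}$ and $\ell=\lceil r^{3/4}\rceil$. Suppose that $h_j\leq a$ and $\E t_j\leq a$ for all $j$. We will find a translation that increases some $t_j$ by $2a$ and changes the measure very little. Below, $C$ denotes absolute constants and $r$ is large.

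The root system is classical. We use the standard coordinates $y=(y_1,\dots,y_n)$, where $n=r+1$ and $\sum y_i=0$ in type $A$, and $n=r$ otherwise. For $j\leq n-2$ we have
$$\alpha_j=e_j-e_{j+1},\qquad\varpi_j(y)=y_1+\dots+y_j,\qquad\langle\alpha_j,2\rho\rangle=2,\qquad\varpi_j(2\rho)\geq j(n-j).$$

\emph{Step-1. The mean gaps.} By assumption, $|\E\varpi_j(y-2\rho)|=|h_j-\E t_j|\leq a$. Hence $|\E y_i-2\rho_i|\leq2a$ for $i\leq n-2$. It follows that
\begin{equation}\label{gap}
\E(y_i-y_k)\geq2(k-i)-4a\geq k-i\qquad\text{if }k\leq n-2\text{ and }k-i\geq4a.
\end{equation}

\emph{Step-2. The translation.} Since $\dim\mathcal G\leq3n^2$, Lemma \ref{press} gives $\sum_{n/3\leq j\leq2n/3}p_j\leq C$. So there is an interval $I\subset[n/3,2n/3]$ of $5\ell$ consecutive integers such that
$$\sum_{j\in I}p_j\leq C\ell/n.$$
Divide $I$ into five intervals of $\ell$ integers. By \eqref{gap}, the first, third and fifth contain indices $j_1<j_2<j_3$ with
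\begin{equation}\label{good}
\E(y_j-y_{j+1})\geq1\qquad\text{for }j=j_1,j_2,j_3.
\end{equation}
Let $c_j$ vanish for $j\leq j_1$ and for $j\geq j_3$, equal $2a$ at $j_2$, and be affine in $j$ on $[j_1,j_2]$ and on $[j_2,j_3]$. Put $v=\sum c_j\alpha_j$ and $\eta=2a/\ell$. The coordinates $v_i$ are constant on $(j_1,j_2]$ and on $(j_2,j_3]$, vanish elsewhere, and satisfy $|v_i|\leq\eta$.

Put $x_\alpha=\langle\alpha,v\rangle/\langle\alpha,y\rangle$ for $\alpha\in\Phi_+$. Then $2\sum x_\alpha=\partial_v\log\pi$, so
\begin{equation}\label{first}
\E\Big[2\sum x_\alpha\Big]=\sum c_jp_j\leq Ca\ell/n.
\end{equation}

\emph{Step-3. The second-order cost.} By Lemma \ref{neg}, the $L^2$-norm of $x_\alpha$ satisfies
$$\|x_\alpha\|_2\leq C\eta/\E\langle\alpha,y\rangle.$$
Put $n^*=\lfloor3n/4\rfloor$. There are two kinds of positive roots with $\langle\alpha,v\rangle\neq0$.

\emph{Case-1.} $\alpha=e_i-e_k$ with $k\leq n^*$. Put $d=k-i$. The interval $[i,k)$ contains one of $j_1,j_2,j_3$, and one of $i,k$ lies in $(j_1,j_3]$. So there are at most $\min\{3d,10\ell\}$ such roots for each $d$. We have $\E\langle\alpha,y\rangle\geq1$ by \eqref{good}, and $\E\langle\alpha,y\rangle\geq d$ when $d\geq4a$ by \eqref{gap}.

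\emph{Case-2.} All other roots. Each has the form $e_i-e_k$ with $k>n^*$, or $e_i+e_k$, $e_i$ or $2e_i$, for some $i\in(j_1,j_3]$. There are at most $C\ell n$ of them. On $\mathfrak a_+$ each satisfies $\langle\alpha,y\rangle\geq y_i-y_{n^*}$. Thus $\E\langle\alpha,y\rangle\geq n/C$ by \eqref{gap}.

Summing over both cases, and using $\log n\leq a^2\leq\ell$, we obtain
\begin{equation}\label{second}
\begin{aligned}
Q&:=\sum\|x_\alpha\|_2^2\leq C\eta^2\big(a^2+\log n+\ell/n\big)\leq Ca^4/\ell^2,\\
R&:=\sum\|x_\alpha\|_2\leq C\eta\big(a^2+\ell\log n+\ell\big)\leq Ca\log n.
\end{aligned}
\end{equation}

\emph{Step-4. The contradiction.} Let $B=\{y\in P_+\mid\sum x_\alpha^2\leq1/4\}$. By Markov's inequality, $\Prob(B)\geq1-4Q$.

If $y\in B$, then $|x_\alpha|\leq1/2$ for all $\alpha$, so $y-v\in\mathfrak a_+$. Since $u_\nu(v)\geq0$, it follows from \eqref{poly} that $y-v\in P_+$. Moreover, $t_{j_2}(y-v)=t_{j_2}(y)+2a\geq2a$. The inequality $\log(1-x)\geq-x-x^2$ for $|x|\leq1/2$ gives, on $B$,
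$$\frac{\pi(y-v)}{\pi(y)}=\prod(1-x_\alpha)^2\geq1-2\sum x_\alpha-2\sum x_\alpha^2.$$
We change variables, and estimate $\sum x_\alpha$ on the complement of $B$ by the Cauchy-Schwarz inequality. This yields
$$\Prob(t_{j_2}\geq2a)\geq\E\Big[1_B\,\frac{\pi(y-v)}{\pi(y)}\Big]\geq1-6Q-\E\Big[2\sum x_\alpha\Big]-4R\sqrt Q.$$
By \eqref{first} and \eqref{second}, the three error terms are $O(r^{-7/10})$, $O(r^{-1/20})$ and $O(r^{-3/20}\log r)$. So the left-hand side tends to $1$ as $r\to\infty$. But $t_{j_2}\geq0$ and $\E t_{j_2}\leq a$, so the left-hand side is at most $1/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $M$ is toroidal, for each $j$ there is a positive integer $k_j$ such that $k_j\varpi_j$ is one of the $u_\nu$. By \eqref{poly}, $k_jh_j\leq1$. In particular $h_j\leq1$ for all $j$, so Proposition \ref{repel} gives an index $j$ with $\E t_j>r^{1/5}$. By \eqref{delta},
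$$\delta(M)^{-1}\geq\E[1-k_j\varpi_j(y-2\rho)]\geq k_j\,\E t_j>r^{1/5}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A $\mathbb Q$-Fano variety with a singular K\"ahler-Einstein metric is K-semistable \cite{Be}. This gives the first statement of (1). By \cite{LTZ}, on a smooth Fano compactification of a semisimple group with no K\"ahler-Einstein metric, every solution of the normalized K\"ahler-Ricci flow is of Type II. This gives the second statement.

For (2), there are only finitely many simple groups of rank less than $r_0$. By \cite{LL}, each of them has only finitely many $\mathbb Q$-Fano compactifications with a singular K\"ahler-Einstein metric.
\end{proof}

\begin{rem}
Proposition \ref{repel} also restricts the compactifications that are not toroidal. By \cite{De2}, K-semistability is equivalent to $\E t_j\leq h_j$ for all $j$. Hence a K-semistable $\mathbb Q$-Fano compactification of a simple group of large rank has $\max_jh_j>r^{1/5}$.
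\end{rem}

\section{Appendix: Two power sums}

\begin{lem}\label{waring}
Let $U\subset\mathbb R^2$ be the non-empty open set
$$U=\{(48s,\ 48s^2+12\tau)\mid0<s<1/4,\ 0<\tau<s^2\}.$$
Every rational point of $U$ has the form $\big(\sum_{i=1}^{96}z_i^2,\ \sum_{i=1}^{96}z_i^4\big)$ with distinct rationals $z_i\in(0,1)$.
\end{lem}

\begin{proof}
The numbers $s$ and $\tau$ are rational. By Lagrange's theorem, $\tau=q_1^2+\dots+q_4^2$ with $q_l\in\mathbb Q$, and $|q_l|<s$. The eight numbers $s\pm q_l$ lie in $(0,1/2)$. Their sum is $8s$, and the sum of their squares is $8s^2+2\tau$.

For each of these eight numbers $R$, choose $w\in\mathbb Q^4$ with $|w|^2=R$, again by Lagrange's theorem. The twelve numbers $|w_i\pm w_j|$, $i<j$, are at most $\sqrt{2R}<1$. They satisfy
$$\sum_{i<j,\,\pm}(w_i\pm w_j)^2=6R,\qquad\sum_{i<j,\,\pm}(w_i\pm w_j)^4=6R^2,$$
where the second formula is Liouville's identity from Waring's problem. The resulting $96$ numbers have the required power sums.

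By stereographic projection from one rational point, the rational points are dense in each sphere $|w|^2=R$. We may therefore choose the eight vectors $w$ one after another, each avoiding finitely many hyperplanes, so that the $96$ numbers are non-zero and distinct.
\end{proof}

\end{document}
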